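\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\hP}{\widehat{\mathbf P}}
\newcommand{\hE}{\widehat{\mathbf E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Asl}{\operatorname{Asl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathsf B}
\newcommand{\T}{\mathsf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bs}{\bar\sigma}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\emph{Step #1.}}\ }

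\title{Universality of aging in logarithmically correlated landscapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Bouchaud's trap dynamics at low temperature in a logarithmically correlated Gaussian landscape. For the planar discrete Gaussian Free Field (DGFF), Cortines, Louidor, Ma and Svejda proved Arcsine-Law aging in a polylogarithmic window of times just below equilibration. We prove it in every dimension $d\ge2$ and for every Gaussian field whose covariance is logarithmic up to a bounded error. In the plane, the result covers all times between the escape from the starting vertex and equilibration. It also holds in infinite volume, where, for a class of fields containing the pinned DGFF, it holds for almost every realization of the field. When $d\ge3$, aging sets in above the static freezing temperature, and on the torus its parameter varies with the time scale. The proof conditions the field on the path of the walk. The conditional law is log-concave, and this turns first-order estimates into localization at bounded distance.
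\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Model and statement of aging}
Fix $d\ge2$. Let $\T_N$ be the box $(-N,N)^d\cap\Z^d$ with periodic boundary conditions, and let $\T_\infty:=\Z^d$. We write $\|x-y\|$ for the supremum distance in $\T_N$ and set
\[
\ell(x,y):=\log(1\vee\|x-y\|),\qquad \B_j(x):=\{y:\|x-y\|\le e^j\}.
\]
The landscape is a centered Gaussian field $h$ on $\T_N$. In finite volume we assume that there are $g>0$ and $K\ge1$, independent of $N$, such that for all $x,y$,
\begin{equation}\label{e:LC}
\begin{gathered}
\bigl|\Cov(h_x,h_y)-(\Var h_x-g\,\ell(x,y))_+\bigr|\le K,\\
\Var h_x\le g\log N+K,\qquad \Var h_0\ge g\log N-K .
\end{gathered}
\end{equation}
In infinite volume we assume that
\begin{equation}\label{e:LCi}
h_0=0,\qquad |D(x,y)-g\,\ell(x,y)|\le K,\quad\text{where } D(x,y):=\tfrac12\Var(h_x-h_y).
\end{equation}

Any field with covariance $g(\log N-\ell)+O(1)$ satisfies \eqref{e:LC}. So does the planar DGFF with zero boundary conditions, with $g=2/\pi$. Indeed, comparison with a ball and with a half-plane shows that its covariance is $g(\log\delta_x-\ell(x,y))_++O(1)$, where $\delta_x$ is the distance from $x$ to the complement of the box. The four-dimensional membrane model is another example \cite[Theorem~1.4]{Sch}. The DGFF on $\Z^2$ pinned at the origin satisfies \eqref{e:LCi}, with $D$ given by the potential kernel.

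Given $h$ and $\beta>0$, let $X$ be the Markov chain that starts at $0$ and jumps from $x$ to each neighbor at rate $\frac1{2d}e^{-\beta h_x}$. Write $\P^h:=\P(\,\cdot\mid h)$. We shall compare the quenched two-time correlation function
\[
\Pi_R(t,s):=\P^h\bigl(\|X_{t+s}-X_t\|\le R\bigr)
\]
with the Generalized Arcsine Law
\[
\Asl_\lambda(v):=\frac{\sin\lambda\pi}{\pi}\int_0^vu^{\lambda-1}(1-u)^{-\lambda}\dif u .
\]
With $\fg_N:=\log N$ if $d=2$ and $\fg_N:=1$ if $d\ge3$, set
\[
\alpha:=\frac2{\sqrt g},\qquad
\mathfrak m_N:=\sqrt{2dg}\,\log N-\frac{3\sqrt g}{2\sqrt{2d}}\log\log N,\qquad
t_N^{\rm eq}:=\fg_N\,e^{\beta\mathfrak m_N}.
\]

\begin{thm}[Aging in finite volume]\label{t:1}
Assume \eqref{e:LC} and let $\beta>\alpha$. Suppose that
\begin{equation}\label{e:range}
\frac{\log t_N}{\sqrt{\log N}}\to\infty,\qquad \frac{t_N}{t_N^{\rm eq}}\to0,\qquad
\max\Bigl\{\frac\alpha\beta,\ \frac{\log t_N}{g\beta^2\log N}\Bigr\}\to\lambda<1 .
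\end{equation}
Then for every $\theta>0$,
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\ \E\,\Bigl|\Pi_R(t_N,\theta t_N)-\Asl_\lambda\bigl(\tfrac1{1+\theta}\bigr)\Bigr|=0 .
\]
\end{thm}

When $d=2$, the third condition in \eqref{e:range} follows from the second, and $\lambda=\alpha/\beta$. The first condition cannot be weakened. If $\log t_N=O(\sqrt{\log N})$, then the first holding time exceeds $(1+\theta)t_N$ with a probability whose lower limit is bounded away from zero uniformly in $\theta$. As for the second condition, $t_N^{\rm eq}$ is the scale on which the dynamics in the DGFF equilibrates \cite{CGL}.

\begin{thm}[Aging in infinite volume]\label{t:2}
Assume \eqref{e:LCi} and let $\beta>\alpha$.
\begin{enumerate}[(i)]
\item For every $\theta>0$,
\[
\lim_{R\to\infty}\limsup_{t\to\infty}\ \E\,\Bigl|\Pi_R(t,\theta t)-\Asl_{\alpha/\beta}\bigl(\tfrac1{1+\theta}\bigr)\Bigr|=0 .
\]
\item Suppose also that
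\begin{equation}\label{e:R}
|D(x,z)-D(y,z)|\le K\Bigl(\frac{\|x-y\|}{\|x-z\|}\Bigr)^{1/K}\quad\text{whenever } 0<\|x-y\|\le\tfrac12\|x-z\| .
\end{equation}
Then for almost every $h$ and all $\theta>0$,
\[
\lim_{R\to\infty}\limsup_{t\to\infty}\ \Bigl|\Pi_R(t,\theta t)-\Asl_{\alpha/\beta}\bigl(\tfrac1{1+\theta}\bigr)\Bigr|=0 .
\]
\end{enumerate}
\end{thm}

The gradient of the potential kernel at $x$ is $O(1/\|x\|)$, so part (ii) applies to the pinned DGFF.

\subsection{The trapping landscape}\label{s:land}
Both theorems come from a description of the trap that the walk currently occupies. We work along a sequence of times $t$ in one of three regimes:
\begin{itemize}
\item[(F)] the setting of Theorem~\ref{t:1}, with $t=t_N$;
\item[(I)] the setting of Theorem~\ref{t:2}(i), with any sequence $t\to\infty$;
\item[(A)] the setting of Theorem~\ref{t:2}(ii), with $t=e^k/c$, $k=1,2,\dots$, for a fixed $c>0$.
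\end{itemize}
In (I) and (A) we put $N=\infty$ and $\lambda=\alpha/\beta$. Limits are taken along the sequence, whose index is usually suppressed. For functions of $h$, \emph{convergence means convergence in probability in} (F) \emph{and} (I), \emph{and almost sure convergence in} (A). Let
\[
n:=\min\Bigl\{\frac{\log t}{2\sqrt g\beta},\ \log N\Bigr\}.
\]
To first order, $n$ is the logarithm of the distance travelled by time $t$.

Let $T$ be an independent exponential time of mean $t$, and define
\[
M_y:=\frac1t\int_0^T\one_{\{X_v=y\}}\dif v,\qquad M:=\sum_yM_y=\frac Tt,\qquad A_j:=\sum_{y\in\B_j(X_T)}M_y .
\]
In particular $A_{-1}=M_{X_T}$. Let $\Gamma$ be the Gamma law with shape $1-\lambda$ and rate one.

\begin{thm}[Time spent in the current trap]\label{t:gamma}
In each regime there is a deterministic sequence of integers $j^*\sim n$ with the following property. For every deterministic sequence of integers $j\to\infty$ with $j\le j^*$, the law of $A_j$ under $\P^h$ converges to $\Gamma$.
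\end{thm}

The limit does not depend on $j$, so the walk spends a negligible amount of time at intermediate distances from $X_T$. Moreover, the vertex $X_T$ itself accounts for a positive share of the time.

\begin{thm}[Time spent at the current vertex]\label{t:atom}
Let $\Omega(\delta):=\P^h(A_{-1}\le\delta)$. In each regime, $\lim_{\delta\downarrow0}\limsup\E\,\Omega(\delta)=0$. In regime {\rm(A)}, also $\lim_{\delta\downarrow0}\limsup\Omega(\delta)=0$ almost surely.
\end{thm}

\subsection{Interpretation and context}
Carpentier and Le Doussal \cite{CL} predicted glassy behavior for a particle in a logarithmically correlated potential. For the planar DGFF, the low-temperature Gibbs measure was described by Biskup and Louidor \cite{BL}, and the dynamics on the scale $t_N^{\rm eq}$ by Cortines, Gold and Louidor \cite{CGL}.

The closest earlier work is that of Cortines, Louidor, Ma and Svejda \cite{CLMS}. Their main theorem is the annealed form of Theorem~\ref{t:1} for the planar DGFF, at times $t_N=t_N^{\rm eq}(\log N)^{-\gamma\beta/\alpha}$ with $\gamma$ in a compact subset of $(0,1)$. They note that a quenched version in probability follows, and they pose shorter time scales and infinite volume as open questions. Their proof uses the Gibbs--Markov property and the extremal cluster law. Neither tool is available under \eqref{e:LC}. Indeed, bounds of order one on the covariance do not even force the centered maximum to converge in law \cite{DRZ}. On the static side, universality in comparable generality was proved by Ding, Roy and Zeitouni \cite{DRZ} for tightness of the maximum, and by Ganguly and Nam \cite{GN} for Poisson--Dirichlet statistics.

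Theorem~\ref{t:2}(ii) is the analogue of the almost sure aging theorem of Ben Arous, \v Cern\'y and Mountford \cite{BCM} for independent traps on $\Z^2$. A parameter that varies with the time scale, as in \eqref{e:range} for $d\ge3$, is familiar from the Random Energy Model \cite{BC}. For $d\ge3$ the threshold $\alpha$ is smaller than the static critical value $\sqrt{2d/g}$, because the range of the walk is only two-dimensional. The same mechanism appears in the study of Liouville Brownian motion in higher dimensions \cite{BG}.

We identify the limit by Gaussian integration by parts. This step is a dynamical relative of the Ghirlanda--Guerra identities \cite{GG}, which Arguin and Zindy \cite{AZ} used to derive Poisson--Dirichlet statistics from first-order information on a log-correlated field. By itself, that method resolves distances only on a logarithmic scale. The main additional ingredient here is Proposition~\ref{p:cond}, which reaches distances of order one. Its physical picture resembles counterion condensation \cite{Man}, and the termination point transition that \cite{CLRS} relates to the Seiberg bound.

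\subsection{Heuristics}
Take $g=1$ and $N=\infty$. Condition on the path of the underlying simple random walk until the moment corresponding to $T$, and let $x=X_T$. The law of the field is then tilted by $\exp(\beta h_x-\sum_yw_ye^{\beta h_y})$, where $w$ is proportional to the local time of the path. The mean of the tilted field is the potential of a charge $\beta$ at $x$, screened by charges $-\beta\rho(y)$, where $\rho(y)$ is the conditional mean of $M_y$. As a function of $j=\log\|y-x\|$, this mean decreases with slope $\fs(j)=\beta(1-\rho(\B_j(x)))$.

The field rises by about $2n$ on the way to $x$, so the slope averages to $2$. On the other hand, the path meets at most about $e^{2j}$ vertices of $\B_j(x)$. By log-concavity, the field on these vertices exceeds its mean by at most about $2j$. If the slope were larger than $2+\delta$ at some large $j$, the next annulus would therefore carry an exponentially small charge, and the slope could never come down to $2$. So the screening is complete at bounded distance, and the charge near $x$ is $\rho\approx1-2/\beta$. This is the mean of $\Gamma$. Integration by parts gives the whole law, which is that of the age of a stable regenerative set at an exponential time.

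\subsection{Open questions}
We do not know whether \eqref{e:R} can be removed from Theorem~\ref{t:2}(ii). Our argument also needs the jump chain to be independent of the field, so it does not cover the dynamics in \cite[Subsection~1.5.1]{CLMS}, whose rates depend on both endpoints of an edge. Finally, the role of log-concavity suggests an extension to uniformly convex gradient fields.

\subsection{Paper outline and general notation}
Section~\ref{s:2} deduces aging from Theorems~\ref{t:gamma} and~\ref{t:atom}, which are proved in Section~\ref{s:3}. Section~\ref{s:4} contains the estimates for the field, and the appendix those for simple random walk. No result of \cite{CLMS} is used.

Replacing $(h,\beta)$ by $(h/\sqrt g,\beta\sqrt g)$, \emph{we assume from now on that $g=1$}. Constants $c,C$ may change from line to line, and inequalities are asserted only far enough along the sequence. Put
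\[
b:=\frac{\log t}{\beta n}.
\]
Then $b\to\beta\lambda<\beta$ and $2\le b\le\sqrt{2d}$, and $b=2$ unless $n=\log N$. We use the error scale
\[
\omega:=n^{4/5}\ \text{ if }N=\infty,\qquad \omega:=n^{4/5}\vee n^{1/2}(\log N)^{1/4}\ \text{ if }N<\infty,
\]
and set $m:=\lfloor n-\sqrt{n\omega}\rfloor$. Thus $\omega\ll n-m\ll n$, and $\omega\gg\sqrt{\log N}$ in regime (F). An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is $1-o(1)$ when $N<\infty$, and at least $1-Ce^{-\sqrt n}$ when $N=\infty$.

\section{Aging}\label{s:2}

\subsection{High-level proof}
Let $Y$ be a rate-one simple random walk on $\T_N$, independent of $h$, with local times $L_s(y)$ and hitting times $H_{\mathsf A}$. A subscript on $\P$ or $\E$ denotes a starting point. We realize $X$ as $Y\circ S^{-1}$, where
\[
S(s):=\sum_yL_s(y)e^{\beta h_y}.
\]
Lemma~\ref{l:lower} shows that $S(\infty)=\infty$ almost surely, so $X$ does not explode. Let $\sigma:=S^{-1}(T)$. Given $h$, the variable $\sigma$ is the lifetime of $Y$ killed at rate $\kappa_y:=e^{\beta h_y}/t$ at $y$. The walk dies at $X_T$, and $M_y=\kappa_yL_\sigma(y)$.

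For each integer $0\le j\le\log N$, fix a partition of $\T_N$ into rectangular \emph{$j$-cells} with between $e^j/4$ and $e^j$ vertices per side. Let $h^j_x$ be the average of $h$ over the $j$-cell containing $x$, and put
\[
\phi_j(x):=h_x-h_x^j .
\]
Call $x$ \emph{$j$-regular} if $N<\infty$ and $\Var h_x\ge j+2K+1$, or if $N=\infty$ and $\ell(0,x)\ge j+1$.

We need three propositions. The first is a law of large numbers.

\begin{prop}\label{p:lln}
There is a deterministic $\bs$ with
\begin{equation}\label{e:bs}
e^{2n}/n\le\bs\le e^{b^2n/2+C\omega},\qquad \bs=o(N^d\fg_N)\ \text{ if }N<\infty,
\end{equation}
such that w.o.p.\ the event
\[
\cE:=\bigl\{\sigma\le\bs,\ \ X_T\text{ is $m$-regular},\ \ \ell(0,X_T)\ge n-C\omega\bigr\}
\]
occurs and $|\phi_m(X_T)-bm|\le C\sqrt{n(n-m)}$.
\end{prop}

The second excludes a return to the current trap from far away.

\begin{prop}\label{p:return}
Let $j^*\sim n$ and let $i\to\infty$ slowly enough. Then, uniformly in $h$,
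\[
\P^h\bigl(\sigma\le\bs,\ X\text{ leaves }\B_{j^*}(X_T)\text{ between its first visit to }\B_i(X_T)\text{ and time }T\bigr)\to0 .
\]
\end{prop}

The third allows us to pass from exponential times to fixed times.

\begin{prop}\label{p:reg}
For $R,u,s>0$ and $0\le\delta'\le\delta\le1$, both $\Pi_R((u+\delta')t,st)$ and $\Pi_R(ut,(s+\delta')t)$ differ from $\Pi_R(ut,st)$ by at most $(u^{-1}+s^{-1})e^{u+s+1}\Omega(\delta)$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{t:1} and~\ref{t:2}]
Let $j\to\infty$ be deterministic integers with $\limsup j/n<1$, and set
\[
f(u,s):=\Pi_{e^j}(ut,st),\qquad f_\infty(u,s):=\Asl_\lambda\bigl(\tfrac u{u+s}\bigr).
\]
We first show that in each regime
\begin{equation}\label{e:unif}
\sup_{\mathcal K}|f-f_\infty|\to0\qquad\text{for every compact }\mathcal K\subset(0,\infty)^2 .
\end{equation}

\step1 For $q\ge0$,
\begin{equation}\label{e:lap}
\iint e^{-(u+s)-qs}f(u,s)\dif u\dif s
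=\E^h\Bigl[\frac1t\int_0^T\one_{\{X_v\in\B_j(X_T)\}}e^{-q(T-v)/t}\dif v\Bigr].
\end{equation}
Take $j^*$ from Theorem~\ref{t:gamma} and $i\le j$ as in Proposition~\ref{p:return}. The variables $A_i\le A_{j^*}\le M$ are uniformly integrable, and the first two have the same limit law. Hence $\E^h[A_{j^*}-A_i]\to0$. Also $\P^h(\sigma>\bs)\to0$, by Proposition~\ref{p:lln} and, in regime (A), the summability of $e^{-\sqrt n}$.

Let $T'$ be the first visit of $X$ to $\B_i(X_T)$. With $\P^h$-probability tending to one, $X$ stays in $\B_{j^*}(X_T)$ during $[T',T]$. On this event $A_i\le(T-T')/t\le A_{j^*}$. Moreover, the set $\{v\le T:X_v\in\B_j(X_T)\}$ differs from $[T',T]$ by a set of measure at most $t(A_{j^*}-A_i)$. By Theorem~\ref{t:gamma}, the right side of \eqref{e:lap} therefore converges to
\[
\int\Gamma(\mathrm da)\int_0^ae^{-qs}\dif s .
\]
Let $B$ have the Beta$(1-\lambda,\lambda)$ law. Then $f_\infty(u,s)=\P((u+s)B\ge s)$, and the product of $B$ with an independent standard exponential variable has law $\Gamma$. So the last display equals $\iint e^{-(u+s)-qs}f_\infty\dif u\dif s$.

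\step2 Apply Step~1 with $t/c$ in place of $t$. Since $f_\infty$ is invariant under dilations, the integral of $f-f_\infty$ against $e^{-c(u+s)-c's}$ tends to zero for all integers $c\ge1$ and $c'\ge0$. By the Stone--Weierstrass theorem, these functions span a dense subspace of $L^1((0,\infty)^2)$. As $|f-f_\infty|\le1$, the average of $f-f_\infty$ over $[u,u+\delta]\times[s,s+\delta]$ tends to zero for fixed $u,s,\delta$. The convergence is uniform on $\mathcal K$, because these averages are $C/\delta$-Lipschitz in $(u,s)$.

By Proposition~\ref{p:reg}, $f$ differs from its average by at most $C_{\mathcal K}\Omega(\delta)$ on $\mathcal K$. Letting $\delta\downarrow0$, we obtain \eqref{e:unif} from Theorem~\ref{t:atom} and the continuity of $f_\infty$.

\step3 The sequence $j$ may diverge arbitrarily slowly, and $\Pi_R$ is monotone in $R$. So \eqref{e:unif} gives Theorem~\ref{t:1} and Theorem~\ref{t:2}(i).

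For Theorem~\ref{t:2}(ii), write a general time as $ue^k$ with $u\in[1,e]$. By \eqref{e:unif} and monotonicity, almost surely $\limsup_t\Pi_R(t,\theta t)\le f_\infty(1,\theta)$ for all $R$ and $\theta$. For the lower bound, fix a compact $\Theta\subset(0,\infty)$ and put
\[
\Delta_{j,k}:=\sup_{u\in[1,e],\,\theta\in\Theta}\bigl(f_\infty(1,\theta)-\Pi_{e^j}(ue^k,\theta ue^k)\bigr)_+ ,
\]
which is non-increasing in $j$. Suppose that $\P(\inf_j\limsup_k\Delta_{j,k}>\epsilon)>\epsilon$ for some $\epsilon>0$. Then there are integers $k_1<k_2<\cdots$, with $k_j\ge j^2$, such that
\[
\P\Bigl(\max_{k_j\le k<k_{j+1}}\Delta_{j,k}>\epsilon\Bigr)>\epsilon\qquad\text{for every } j .
\]
This contradicts the almost sure convergence \eqref{e:unif} for the sequence that equals $j$ on $[k_j,k_{j+1})$.
\end{proof}

\begin{rem}
By \eqref{e:unif}, the same limit holds for every deterministic radius $R\to\infty$ with $\limsup(\log R)/n<1$. For the DGFF in a box, distances may also be measured in $\Z^2$ rather than on the torus. Indeed, on $\cE$ the vertex $X_T$ is at distance at least $ce^m$ from the boundary, so Step~1 is unchanged. The proof of Proposition~\ref{p:reg} applies to any event that depends on the two positions.
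\end{rem}

\subsection{Key dynamical lemma}
The vertex $X_T$ is selected by both the field and the path. The next lemma bounds the resulting bias on the path, in an arbitrary environment.

\begin{lem}\label{l:bias}
Let $0\le j\le m$. For each $x$, let $\tau_x\ge H_{\B_j(x)}$ be a stopping time of $Y$. Suppose that, given $Y$ up to time $H_{\B_j(x)}$, the probability of $\{\tau_x\le\bs\}$ is at most $\delta$. Then for every $h$,
\[
\P^h(\tau_{X_T}\le\sigma\le\bs)\le Ce^{2dj}\delta .
\]
\end{lem}

\begin{proof}
Fix $x$, and write $H=H_{\B_j(x)}$ and $q_x=\P^h_x(X_T=x)$. From any starting point, the probability of dying at $x$ is at most $q_x$. The strong Markov property gives
\[
\P^h(X_T=x,\ \tau_x\le\sigma\le\bs)\le\E^h\bigl[e^{-S(H)/t};\ \tau_x\le\bs\bigr]\,q_x\le\delta\,\P^h(H\le\sigma)\,q_x .
\]
By \eqref{e:std}, from any point of $\B_j(x)$ the unkilled walk reaches $x$ before leaving $\B_{j+1}(x)$ with probability at least $ce^{-dj}$. Along such a path, the killed walk either dies in $\B_{j+1}(x)$ or arrives at $x$ alive. Hence
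\[
\P^h(X_T\in\B_{j+1}(x))\ge ce^{-dj}\,\P^h(H\le\sigma)\,q_x .
\]
Combine the two displays and use $\sum_x\P^h(X_T\in\B_{j+1}(x))\le Ce^{dj}$.
\end{proof}

\subsection{Proof of additional high-level statements}
Proposition~\ref{p:lln} is proved in Subsection~\ref{s:first}.

\begin{proof}[Proof of Proposition~\ref{p:return}]
Let $\tau_x$ be the first time at which $Y$ has visited $\B_i(x)$, then left $\B_{j^*}(x)$, and then reached $x$. By Lemma~\ref{l:rw}(a), Lemma~\ref{l:bias} applies with some $\delta\to0$ that does not depend on $i$. It suffices to require that $i\le m\wedge j^*$ and $e^{2di}\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:reg}]
Measure time in units of $t$, and let $p_v(y,x):=\P^h_y(X_v=x)$. By reversibility and the spectral theorem, $p_v(x,x)$ is non-increasing in $v$. Decomposing at the first visit to $x$, we get
\[
p_{v+\delta'}(y,x)\le p_v(y,x)+\P^h_y\bigl(X_{v+\delta'}=x,\ x\notin X[0,v]\bigr).
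\]
Sum over $x$ and recall that the semigroup contracts total variation distance. For every $v\le s$ this gives
\[
d_{\rm TV}\bigl(p_{s+\delta'}(y,\cdot),p_s(y,\cdot)\bigr)\le\P^h_y\bigl(X_{v+\delta'}\notin X[0,v]\bigr).
\]
Now take $y=X_u$ with $u\ge0$, and average over $v\in[0,s]$.

Let $\mathcal O_v(x)$ be the time spent by $X$ at $x$ before time $v$. If $X_{u+v+\delta'}=x\notin X[u,u+v]$, then $u+v+\delta'$ is at most $\delta'$ later than the first visit to $x$ after time $u$. So the set of such $v\le s$ has measure at most $\delta\wedge\mathcal O_{u+s+1}(x)$. Furthermore,
\[
\sum_x\delta\wedge\mathcal O_{u+s+1}(x)=\int_0^{u+s+1}\one_{\{\mathcal O_v(X_v)\le\delta\}}\dif v,\qquad
\Omega(\delta)=\int_0^\infty e^{-v}\,\P^h(\mathcal O_v(X_v)\le\delta)\dif v .
\]
It follows that
\[
\E^h\,d_{\rm TV}\bigl(p_{s+\delta'}(X_u,\cdot),p_s(X_u,\cdot)\bigr)\le s^{-1}e^{u+s+1}\Omega(\delta).
\]
This controls the change in $s$. The same bound with $(0,u)$ in place of $(u,s)$ controls the change in $u$, by the Markov property.
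\end{proof}

\section{The trapping landscape}\label{s:3}
In this section and in Subsection~\ref{s:cond}, we write $x=X_T$, $\B_j=\B_j(x)$, $\phi_j=\phi_j(x)$ and $w_y=L_\sigma(y)/t$. Thus $M_y=w_ye^{\beta h_y}$.

\subsection{The field conditioned on the path}
Let $\xi:=(Y_s)_{s\le\sigma}$. It determines $x$, $w$ and the event $\cE$. To compute moments of quenched expectations we add copies $\xi^1,\dots,\xi^p$ of $\xi$, all conditionally independent given $h$. A superscript $r$ marks a quantity computed from $\xi^r$.

A \emph{tilt} is a triple $(p,l,\psi)$ of the following kind. The integer $p\ge0$ is at most $1$ in regimes (F) and (I), and at most $(\log n)^2$ in regime (A). The integer $l$ is at least $-1$. The function $\psi\in C^2([0,\infty))$ satisfies
\[
|\psi(a)|\le1,\qquad|\psi'(a)|+a|\psi''(a)|\le1 .
\]
Given a tilt, let $F:=\E^he^{\psi(A_l)}$, and let $\hP$ have density $\prod_{r\le p}e^{\psi(A^r_l)}/\E F^p$ with respect to $\P$. Under $\hP$ the following hold.
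\begin{itemize}
\item[(T1)] Given $h$, the paths are independent, $\xi$ has its original law, and each $\xi^r$ has density at most $e^2$ with respect to its original law.
\item[(T2)] The law of $h$ has density $F^p/\E F^p\le e^{2p}$ with respect to its original law. In particular, an event for $(h,\xi)$ that holds w.o.p.\ has $\hP$-probability $1-o(1)$.
\end{itemize}

\begin{prop}\label{p:tilt}
There is a deterministic sequence of integers $j^*\sim n$ such that, for every sequence of tilts,
\begin{enumerate}[(i)]
\item the law of $A_j$ under $\hP$ converges to $\Gamma$ whenever $j\to\infty$ and $j\le j^*$;
\item the variables $1/A_{-1}$ are tight under $\hP$.
\end{enumerate}
\end{prop}

Since the sequence of tilts is arbitrary, both statements hold uniformly over tilts.

Given $(h,Y)$, the variable $\sigma$ has density $t^{-1}e^{\beta h_{Y_s}-S(s)/t}$. By Bayes' formula, the conditional law of $h$ under $\hP$, given all the paths, is
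\begin{equation}\label{e:Q}
Q(\mathrm dh)\propto e^{\beta h_x-M-U}\,\P(\mathrm dh),\qquad
U:=\sum_{r=1}^p\bigl(-\beta h_{x^r}+M^r-\psi(A_l^r)\bigr).
\end{equation}
Here $M$ and $U$ are viewed as functions of finitely many coordinates of $h$. Both are convex. To see this for $U$, note that $M^r-A^r_l$ and $\log A_l^r$ are convex in $h$, and that $u\mapsto e^u-\psi(e^u)$ is convex and non-decreasing. Writing $\partial_z=\partial/\partial h_z$, we also have $\sum_z|\partial_zU|\le\beta\sum_r(1+2M^r)$. So (T1) gives
\begin{equation}\label{e:gradU}
\hE\Bigl[\sum_z|\partial_zU|\ \Big|\ h\Bigr]\le Cp .
\end{equation}
The influence of the extra paths on the field near $x$ is measured by
\[
\vartheta:=\E_Q\sum_z\chi(z)\,|\partial_zU|,\qquad
\chi(z):=\max_{y\in\B_m}\frac{|\Cov(h_y-h_x,h_z)|}{1+\ell(x,y)} .
\]

\subsection{Local estimates}
The following proposition is the core of the argument. It is proved in Subsection~\ref{s:cond}.

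\begin{prop}\label{p:cond}
Fix $W\ge1$ and a sequence $\epsilon\to0$. Consider any sequence of tilts and of realizations of the paths for which $x$ is $m$-regular and
\begin{itemize}
\item[(C1)] $\E_QM^2\le W$ and $\vartheta\le\epsilon$;
\item[(C2)] $w_y\le W(1+\ell(x,y))^2w_x$ for all $y$;
\item[(C3)] $|\{y\in\B_j:w_y>0\}|\le W(1+j)^2e^{(b^2/2+\epsilon)j}$ for all integers $0\le j\le m$;
\item[(C4)] $Q(|\phi_m-bm|\le\epsilon m)\ge1/2$.
\end{itemize}
If $j\to\infty$ and $\limsup j/n<1$, then $\E_QA_j\to1-\lambda$ and $\E_Q|\phi_j/j-b|\to0$.
\end{prop}

Conditions (C2) and (C3) will be checked by means of the next lemma.

\begin{lem}\label{l:path}
Let $\epsilon_0\to0$ be as in Lemma~\ref{l:rw}(c). For every $\delta\in(0,1)$ there is $W$ such that, for every $h$, each of the following events has $\P^h$-probability at most $\delta$:
\begin{enumerate}[(a)]
\item $w_y>W(1+\kappa_x)(1+\ell(x,y))^2w_x$ for some $y$;
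\item $\sigma\le\bs$, and {\rm(C3)} fails with $\epsilon=\epsilon_0$;
\item $x\ne0$, and $\kappa_y>W$ for all $y\in\B_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $G(y,z):=\E^h_yL_\sigma(z)$, which is symmetric. For a fixed vertex $x$, the strong Markov property at the time when the local time at $y$ reaches $a$ gives
\[
\P^h(L_\sigma(y)>a,\ X_T=x)=\P^h(H_y<\sigma)\,e^{-a/G(y,y)}\,\P^h_y(X_T=x)\le e^{-a/G(y,y)}\,\P^h(X_T=x),
\]
with equality for $y=x$. Choose $W'$ so large that $\sum_ye^{-W'(1+\ell(x,y))}\le\delta/2$. Given $X_T=x$, with probability at least $1-\delta$,
\[
L_\sigma(x)\ge\tfrac\delta2G(x,x),\qquad L_\sigma(y)\le W'(1+\ell(x,y))\,G(y,y)\quad\text{for all }y .
\]
By \eqref{e:std},
\[
G(y,y)\le\E_yL_{H_x}(y)+G(x,y)\le C(1+\ell(x,y))+G(x,x).
\]
Since $G(x,x)\ge1/(1+\kappa_x)$, the claim follows.

(b) For $d=2$ we have $b=2$, and (C3) is trivial. For $d\ge3$, let $\tau_x$ be the first time at which the number of visited vertices of $\B_j(x)$ exceeds the bound in (C3). Lemmas~\ref{l:bias} and~\ref{l:rw}(c) bound the probability by $C\sum_{j\ge0}e^{2dj-cW(1+j)^2}$.

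(c) On this event the walk has survived its first holding time in $\{y:\kappa_y>W\}$. That has probability at most $1/W$.
\end{proof}

\subsection{Proofs of trapping landscape results}

\begin{proof}[Proof of Proposition~\ref{p:tilt}]
By Proposition~\ref{p:lln} and (T2), $\hP(\cE)\to1$. We first find $j^*\sim n$ such that, for every sequence of tilts,
\begin{align}
&A_j/A_{-1}\text{ is tight under $\hP$}&&\text{for each fixed }j,\label{e:a}\\
&\hE|A_j-A_{j'}|\to0&&\text{if }j,j'\to\infty\text{ and }j,j'\le j^*,\label{e:b}\\
&\hE\bigl[\,|\phi_j/j-b|\,;\,\cE\bigr]\to0&&\text{if }j\to\infty\text{ and }j\le n/2.\label{e:c}
\end{align}
By (T2), these statements for $p=1$ follow from those for $p=0$. In Steps~1--3 we therefore assume that either $p=0$ or the regime is (A).

\step1 We claim that $\hE[\vartheta;\cE]\to0$. This is trivial if $p=0$, so consider regime (A). Here
\begin{equation}\label{e:pol}
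\Cov(h_y-h_x,h_z)=[D(y,0)-D(x,0)]-[D(y,z)-D(x,z)].
\end{equation}
Let $m':=(m+n)/2$. On $\cE$ we have $\ell(0,x)>m'$, and $\chi\le C$ by Lemma~\ref{l:cov}(a). So \eqref{e:R} gives
\[
\chi(z)\le C\one_{\{x\in\B_{m'}(z)\}}+Ce^{-(m'-m)/K}.
\]
By Lemma~\ref{l:rw}(b), $\P^h(x\in\B_{m'}(z),\,\cE)\le Cn^{-1/10}$ for all $z$ and $h$. Now (T1) and \eqref{e:gradU} give $\hE[\vartheta;\cE]\le Cpn^{-1/10}\to0$.

\step2 Under $\hP$, the variable $M$ is a standard exponential. Hence $\E_QM^2$ is tight and $\E_QM$ is uniformly integrable. By Step~1 and \eqref{e:abs}, $\max_{y\in\B_j}|h_y-h_x|$ is tight for fixed $j$.

By (T1), Lemma~\ref{l:path} applies under $\hP$. Part (c) now shows that $\kappa_x$ is tight. Parts (a) and (b) then show that (C2) and (C3) hold with probability as close to one as we wish, if $W$ is large. Since $M_y/M_x=(w_y/w_x)e^{\beta(h_y-h_x)}$, we obtain \eqref{e:a}.

\step3 Let $\epsilon\to0$ slowly enough. Then (C4) and the bound $\vartheta\le\epsilon$ hold with probability $1-o(1)$, by Proposition~\ref{p:lln}, Step~1 and Markov's inequality. The two conclusions of Proposition~\ref{p:cond} therefore hold in $\hP$-probability. Since $\E_QA_j\le\E_QM$, and by \eqref{e:abs}, we may take expectations. This gives \eqref{e:c}, together with
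\[
\hE A_j\to1-\lambda\qquad\text{if }j\to\infty\text{ and }\limsup j/n<1 .
\]
For each fixed $\delta>0$, this limit holds uniformly over tilts at $j=\lfloor(1-\delta)n\rfloor$. By a diagonal argument it holds uniformly over tilts at some $j^*\sim n$. As $A_j$ is monotone in $j$, we obtain \eqref{e:b}.

\step4 We now prove (i), for all tilts. On $\cE$ we have $\ell(0,x)\ge m$. So Lemma~\ref{l:rw}(a) lets us choose $i\to\infty$, with $i\le n/2$, so slowly that
\begin{equation}\label{e:deloc}
\sup_{h,z}\P^h(x\in\B_i(z),\,\cE)\to0 .
\end{equation}
Let $j=\lfloor\sqrt i\rfloor$. On $\cE$, Lemma~\ref{l:cov}(b) gives
\[
\gamma_z:=i^{-1}\Cov(\phi_i,h_z)=(1-\ell(x,z)/i)_++O(1/i).
\]
Thus $\gamma_z$ is $1+o(1)$ on $\B_j$, bounded on $\B_i$, and $o(1)$ outside $\B_i$. For $q\ge0$, Gaussian integration by parts in \eqref{e:Q} yields
\[
\E_Q\Bigl[\frac{\phi_i}i\,e^{-qA_j}\Bigr]
=\E_Q\Bigl[e^{-qA_j}\Bigl(\beta\gamma_x-\beta\sum_z\gamma_zM_z-q\beta\sum_{z\in\B_j}\gamma_zM_z-\sum_z\gamma_z\partial_zU\Bigr)\Bigr].
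\]
Integrate this identity over $\cE$ with respect to $\hP$. The term containing $U$ tends to zero. In regime (A) this follows from Step~1, because $|\gamma_z|\le2\chi(z)$. In the other regimes $p\le1$, and it follows from (T1), \eqref{e:gradU} and \eqref{e:deloc}. Using \eqref{e:b}, \eqref{e:c} and $b\to\beta\lambda$, we conclude that
\[
\hE\bigl[e^{-qA_j}\bigl(1-\lambda-(1+q)A_j\bigr)\bigr]\to0 .
\]
The variables $A_j\le M$ are uniformly integrable. The Laplace transform $\mathcal L$ of any limit law therefore satisfies $(1+q)\mathcal L'(q)=-(1-\lambda)\mathcal L(q)$. Hence $\mathcal L(q)=(1+q)^{\lambda-1}$, and the limit is $\Gamma$. This proves (i) for our particular $j$, and \eqref{e:b} extends it to all others.

\step5 Let $\delta\to0$ be any sequence. By \eqref{e:a}, we can let $j\to\infty$ so slowly that $\hP(A_j>\delta^{-1/2}A_{-1})\to0$. Then (i) gives $\hP(A_{-1}\le\delta)\le\hP(A_j\le\delta^{1/2})+o(1)\to0$. This proves (ii).
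\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:gamma} and~\ref{t:atom}]
Let $\varphi\in C_c^2([0,\infty))$. For small $\eta$ of either sign, $\psi:=\log(1+\eta\varphi)$ may be used in a tilt. By (T1) and (T2),
\begin{equation}\label{e:ratio}
F=1+\eta\,\E^h\varphi(A_l),\qquad \frac{\E F^{p+1}}{\E F^p}=1+\eta\,\hE\varphi(A_l).
\end{equation}
Take $l=j$. By Proposition~\ref{p:tilt}(i), the ratio tends to $\bar F:=1+\eta\int\varphi\dif\Gamma$, uniformly in the allowed values of $p$. The cases $p=0,1$ give $F\to\bar F$ in $L^2$. This proves Theorem~\ref{t:gamma} in regimes (F) and (I).

In regime (A), take $p=\lfloor(\log n)^2\rfloor$ and multiply the first $p$ ratios. For every $\epsilon>0$, eventually
\[
\P(F>\bar F+2\epsilon)\le\Bigl(\frac{\bar F+\epsilon}{\bar F+2\epsilon}\Bigr)^p .
\]
As $n\asymp k$, this is summable in $k$. Hence $\limsup F\le\bar F$ almost surely. Using both signs of $\eta$ and a countable dense family of functions $\varphi$, we obtain Theorem~\ref{t:gamma}.

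The first claim of Theorem~\ref{t:atom} is Proposition~\ref{p:tilt}(ii) with $p=0$. For the second, take $l=-1$, $\eta<0$ and $\one_{[2\delta,1/\delta]}\le\varphi\le\one_{(\delta,\infty)}$. By Proposition~\ref{p:tilt}(ii),
\[
\epsilon(\delta):=\limsup\ \sup_{\rm tilts}\ \hP\bigl(A_{-1}\notin[2\delta,1/\delta]\bigr)\longrightarrow0\qquad\text{as }\delta\downarrow0 .
\]
The ratios in \eqref{e:ratio} are at most $1+\eta(1-\epsilon(\delta))+o(1)$. The same argument as above gives $\liminf\E^h\varphi(A_{-1})\ge1-\epsilon(\delta)$ almost surely. Hence $\limsup\Omega(\delta)\le\epsilon(\delta)$.
\end{proof}

\section{Estimates for the field}\label{s:4}

\subsection{Preliminaries: Covariances}
Let $C_0:=\lceil5K+3\rceil$.

\begin{lem}\label{l:cov}
Let $x$ be $j$-regular. For $y,y'\in\B_j(x)$ and all $z$,
\begin{enumerate}[(a)]
\item $\Cov(h_y-h_x,h_z)=\ell(x,z)-\ell(y,z)+O(1)$;
\item $\Cov(h_y-h^j_x,h_z)=(j-\ell(y,z))_++O(1)$;
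\item $\Cov(h_y-h^j_x,h_{y'}-h^j_x)=j-\ell(y,y')+O(1)$.
\end{enumerate}
If $N=\infty$, then {\rm(c)} holds for every $x$. If $N<\infty$ and $j\le\log N-C_0+1$, then every $x\in\B_j(0)$ is $j$-regular and has $\Var h_x=\log N+O(1)$.
\end{lem}

\begin{proof}
Let $N<\infty$ and $v=\Var h_x$. By \eqref{e:LC}, $\Cov(h_x,h_y)\ge K+1$. Applying \eqref{e:LC} with $x$ and $y$ exchanged, we get $|\Var h_y-v|\le2K$. With $x=0$ this proves the last claim of the lemma. It also gives
\[
\Cov(h_y-h_x,h_z)=v\wedge\ell(x,z)-v\wedge\ell(y,z)+O(1).
\]
Since $\ell(x,y)\le v$, we have $v\vee\ell(x,z)=v\vee\ell(y,z)+O(1)$, and (a) follows. For $N=\infty$, (a) follows from \eqref{e:pol}. If $x$ is not regular, it still holds up to a term that does not depend on $z$, and such a term cancels in (c).

The average of $\ell(\cdot,z)$ over the $j$-cell of $x$ is $j\vee\ell(y,z)+O(1)$. This gives (b). The average of $(j-\ell(y,\cdot))_+$ over the same cell is $O(1)$, which gives (c).
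\end{proof}

For deterministic $j=O(n)$, the variance of $h_0^j$ is $O(n)$ if $N=\infty$, and at most $\log N+K$ otherwise. Consequently
\begin{equation}\label{e:avg}
|h_0^j|\le\omega\quad\text{w.o.p.}
\end{equation}

\subsection{Screening: Proof of Proposition~\ref{p:cond}}\label{s:cond}
Below, $\Var$ and $\Cov$ always refer to the original Gaussian law. The Brascamp--Lieb inequality \cite{BrL} states that multiplying a finite-dimensional Gaussian law by a log-concave density cannot increase the variance of a linear functional $\zeta$. Apply it to $Q$ tilted by $e^{a\zeta}$, and integrate twice in $a$. This gives
\begin{equation}\label{e:BL}
\E_Q\,e^{a(\zeta-\E_Q\zeta)}\le e^{a^2\Var\zeta/2},\qquad a\in\mathbb R .
\end{equation}
Let $\rho(z):=\E_QM_z$. Gaussian integration by parts gives
\[
\E_Q\zeta=\beta\Cov(\zeta,h_x)-\sum_z\bigl(\beta\rho(z)+\E_Q\partial_zU\bigr)\Cov(\zeta,h_z).
\]
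Let $x$ be $m$-regular, $1\le j\le m$ and $y\in\B_j$. By Lemma~\ref{l:cov}(b) and the definition of $\vartheta$,
\begin{equation}\label{e:mean}
\E_Q(h_y-h_x^j)=\beta(j-\ell(x,y))-\beta\sum_z\rho(z)(j-\ell(y,z))_++O(1+\E_QM+j\vartheta).
\end{equation}
Since $\Var(h_y-h_x^j)=j+O(1)$, the last display and \eqref{e:BL} imply
\begin{equation}\label{e:abs}
\E_Q|h_y-h_x^j|\le Cj\,(1+\E_QM+\vartheta).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:cond}]
Fix $\delta\in(0,1)$. In this proof, constants may depend on $\delta$ and $W$. For real $u\ge0$, let
\[
\fs(u):=\beta\bigl(1-\rho(\B_u)\bigr),\qquad \Phi(j):=\int_0^j\fs(u)\dif u .
\]
The function $\fs$ is non-increasing, with values in $[-\beta W,\beta]$. Taking $y=x$ in \eqref{e:mean} gives
\begin{equation}\label{e:Phi}
\E_Q\phi_j=\Phi(j)+O(1+\epsilon j).
\end{equation}
By \eqref{e:BL}, the variance of $\phi_j$ under $Q$ is at most $j+C$. So (C4) implies
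\begin{equation}\label{e:total}
\Phi(m)=(b+o(1))\,m .
\end{equation}

\step1 We claim that for all integers $1\le j\le m$,
\begin{equation}\label{e:boot}
\fs(j-1)\ge b+\delta\quad\Longrightarrow\quad \fs(j-1)-\fs(j)\le Ce^{-cj}.
\end{equation}
The hypothesis gives $\Phi(j)\ge(b+\delta)(j-1)-\beta W$. By \eqref{e:Phi} and \eqref{e:BL},
\begin{equation}\label{e:ev1}
Q\bigl(\phi_j\le(b+\delta/2)j\bigr)\le Ce^{-cj}.
\end{equation}
For $y\in\B_j\setminus\B_{j-1}$, the first term in \eqref{e:mean} is at most $\beta$, and the screening term is non-positive. Thus $\E_Q(h_y-h^j_x)\le C(1+\epsilon j)$. Let
\[
\Sigma:=\sum_{y\in\B_j\setminus\B_{j-1}:\ w_y>0}e^{b(h_y-h_x^j)} .
\]
By (C3) and \eqref{e:BL}, $\E_Q\Sigma\le C(1+j)^2e^{(b^2+C\epsilon)j}$. Markov's inequality gives
\begin{equation}\label{e:ev2}
Q\bigl(\Sigma\ge e^{b(b+\delta/4)j}\bigr)\le Ce^{-cj}.
\end{equation}
Outside the events in \eqref{e:ev1} and \eqref{e:ev2}, condition (C2) and the inequality $\beta\ge b$ yield
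\[
A_j-A_{j-1}\le W(1+j)^2M_x\,e^{-\beta\phi_j}\,\Sigma^{\beta/b}\le W(1+j)^2e^{-\beta\delta j/4}M .
\]
On those events we use $A_j\le M$, (C1) and the Cauchy--Schwarz inequality. Altogether $\E_Q(A_j-A_{j-1})\le Ce^{-cj}$, which is \eqref{e:boot}.

\step2 Fix an integer $J$ such that $\sum_{j>J}Ce^{-cj}<\delta$, with the constants of \eqref{e:boot}. If $\fs(J)\ge b+2\delta$, then induction on $j$ gives $\fs(j)\ge b+\delta$ for all $j\le m$. This contradicts \eqref{e:total}. Hence, far enough along the sequence, $\fs(J)<b+2\delta$.

Now let $j\to\infty$ with $\limsup j/m<1$. By monotonicity,
\[
j\,\fs(j)\le\Phi(j)\le\beta J+(b+2\delta)j,\qquad \Phi(m)\le\Phi(j)+(m-j)\,\fs(j).
\]
Combine these bounds with \eqref{e:total}, and recall that $\delta$ is arbitrary. We get $\fs(j)-b\to0$ and $\Phi(j)/j-b\to0$. The first limit says that $\E_QA_j\to1-\lambda$. The second, with \eqref{e:Phi} and the variance bound, gives $\E_Q|\phi_j/j-b|\to0$.
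\end{proof}

\subsection{First-order estimates: Proof of Proposition~\ref{p:lln}}\label{s:first}
We start with two lower bounds on the clock $S$. The first uses the rooted-measure argument from Gaussian multiplicative chaos; see, e.g., \cite{Ber}.

\begin{lem}\label{l:lower}
There is a constant $C$ such that, for every deterministic $u$ with $e^{2n}\le u\le e^{\beta^2n/2}\wedge N^d$, w.o.p.
\[
\log S(u)\ge\beta\sqrt{2n\log u}-C\omega .
\]
\end{lem}

\begin{proof}
Put $n':=\frac12\log u\wedge\log N$, and define $a>0$ by $u=e^{a^2n'/2}$. Then $n\le n'\le Cn$, $2\le a\le\beta\wedge\sqrt{2d}$ and $u\le N^{a^2/2}$. Let $\omega':=n^{3/5}$, $j_0:=\lfloor n'\rfloor-C_0$ and $\Lambda:=\B_{j_0}(0)$.

\step1 We claim that $L_u(\Lambda)\ge ue^{-2\omega'}$ w.o.p. If $u\le N^2e^{\omega'}$, then by Kolmogorov's inequality the walk leaves $\Lambda$ before time $ue^{-2\omega'}$ with probability at most $Ce^{-\omega'}$. Otherwise $\Lambda$ fills a positive fraction of the torus. By \eqref{e:hk}, in each time interval of length $N^2$ the walk then spends time at least $cN^2$ in $\Lambda$ with conditional probability at least $c$. The claim follows in this case too.

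For $j\le n'$, the upper bound in \eqref{e:hk} gives
\[
\E\sum_{\ell(x,y)\le j}L_u(x)L_u(y)\le Cu\bigl(ne^{2j}+ue^{dj}N^{-d}\bigr)\le Cun\,e^{a^2j/2}.
\]
Let $\mu$ be the restriction of $L_u$ to $\Lambda$, normalized to mass one. By Markov's inequality, w.o.p.
\begin{equation}\label{e:frost}
\sum_x\mu(x)\,\mu(\B_j(x))\le e^{a^2(j-n')/2+C\omega'}\qquad\text{for }j=0,\dots,j_0+1 .
\end{equation}
From now on we condition on a path with these two properties.

\step2 Let $\tilde h:=h-h_0^{j_0}$ and $v_y:=\Var\tilde h_y$. By Lemma~\ref{l:cov}(c), the covariance of $\tilde h$ on $\Lambda$ is $n'-\ell+O(1)$. The variable
\[
Z:=\sum_y\mu(y)\,e^{a\tilde h_y-a^2v_y/2}\,\one_{\{\tilde h_y\ge av_y\}}
\]
has mean $1/2$. By the Cameron--Martin formula, $\E[Z;Z>z]\le\sum_x\mu(x)\P(Z^x>z)$, where
\begin{align*}
Z^x&:=\sum_y\mu(y)\,e^{a\tilde h_y-a^2v_y/2+a^2\Cov(\tilde h_x,\tilde h_y)}\\
&\le C\sum_{j=0}^{j_0+1}e^{a(\tilde h_x-\phi_j(x))}\sum_{y\in\B_j(x)}\mu(y)\,e^{a(h_y-h_x^j)+a^2n'/2-a^2j}.
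\end{align*}
The variables $\tilde h_x-\phi_j(x)$ have variance $O(n)$. For each $x$, they are therefore all at most $\omega'$ with probability $1-o(1)$, uniformly in $x$. By Lemma~\ref{l:cov}(c), the inner sum has mean at most $C\mu(\B_j(x))e^{a^2(n'-j)/2}$. Using \eqref{e:frost} and Markov's inequality, we get $\E[Z;Z>e^{C\omega'}]=o(1)$ for a suitable $C$. Hence
\[
\P(Z\ge1/4)\ge\tfrac18e^{-C\omega'}.
\]

\step3 On $\{Z\ge1/4\}$ we have
\[
\Xi:=\log\sum_y\mu(y)e^{\beta\tilde h_y}\ge\beta an'-a^2n'/2-C .
\]
The variable $\Xi$ is a $C\sqrt n$-Lipschitz function of independent standard Gaussians. By Gaussian concentration, $\P(|\Xi-\E\Xi|>r)\le2e^{-cr^2/n}$. Step~2 thus forces $\E\Xi\ge\beta an'-a^2n'/2-Cn^{4/5}$. A second use of concentration gives a bound of the same form for $\Xi$, w.o.p. Finally,
\[
\log S(u)\ge\log L_u(\Lambda)+\beta h_0^{j_0}+\Xi\ge\beta an'-C\omega
\]
w.o.p., by Step~1 and \eqref{e:avg}. Since $an'=\sqrt{2n'\log u}$ and $n'\ge n$, the lemma follows.
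\end{proof}

The second bound is needed only close to equilibrium. It uses \cite[Theorem~1.2]{DRZ} in the following form. If centered Gaussian fields on boxes of side $N$ in $\Z^d$ have covariance $\log N-\ell+O(1)$ uniformly, then their maxima minus $\mathfrak m_N$ are tight.

\begin{lem}\label{l:eq}
In regime {\rm(F)}, $\sigma/(N^d\fg_N)\to0$ in probability.
\end{lem}

\begin{proof}
Fix $\epsilon>0$ and an integer $J$. Inside $\B_{\log N-C_0}(0)$, choose $J$ cubes whose sides and mutual distances are at least $c_JN$. Let $x_1,\dots,x_J$ maximize $h$ on these cubes. By \eqref{e:LC} and Lemma~\ref{l:cov}, the result just quoted applies to each cube. So $\min_ih_{x_i}-\mathfrak m_N$ is tight.

By Lemma~\ref{l:rw}(d), for large $N$ and with probability at least $1-Ce^{-c\epsilon J}$,
\[
S(\epsilon N^d\fg_N)\ge c\,\fg_N\,e^{\beta\min_ih_{x_i}}.
\]
As $t_N=o(t_N^{\rm eq})$, the right side exceeds $T$ with probability $1-o(1)$. Now let $J\to\infty$.
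\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lln}]
We first choose $\bs$, then determine the height of $X_T$, and finally its location.

\step1 Let $u:=e^{b^2n/2+C_1\omega}$, with $C_1$ a large constant. If $u\le N^d/n$, put $\bs:=u$. Lemma~\ref{l:lower} then shows that w.o.p.\ $S(\bs)\ge te^\omega\ge T$. Otherwise put $\bs:=\epsilon_NN^d\fg_N$, where $1/n\le\epsilon_N\to0$ is chosen according to Lemma~\ref{l:eq}. In both cases \eqref{e:bs} holds, and $\sigma\le\bs$ w.o.p.

\step2 Let $j^+:=\lceil n+C\omega\rceil$, with $C$ so large that $\bs\le e^{2j^+-\omega}$ whenever $b=2$. There are two cases.
\begin{itemize}
\item If $j^+\le\log N-C_0$, put $\Lambda:=\B_{j^+}(0)$ and $\bar h:=h_0^{j^+}$. Here $b=2$, so w.o.p.\ $Y$ stays in $\Lambda$ until time $\bs$.
\item Otherwise put $\Lambda:=\T_N$ and $\bar h:=0$. Here $\log N\le n+C\omega$.
\end{itemize}
In both cases $|\bar h|\le\omega$ w.o.p., and $\tilde h:=h-\bar h$ has variance at most $n+C\omega$ on $\Lambda$.

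Let $(\zeta_y)$ be centered Gaussian variables indexed by a deterministic set, independent of $Y$, with variances at most $v$. The expected number of vertices visited by time $\bs$ is at most $\bs+1$. By \eqref{e:bs} and Markov's inequality, w.o.p.
\begin{equation}\label{e:fm}
\sum_yL_{\bs}(y)e^{b\zeta_y}\le e^{b^2(n+v)/2+C\omega},\qquad
\max_{y:\,L_{\bs}(y)>0}\zeta_y\le\frac{b(n+v)}2+C\omega,
\end{equation}
where $C$ does not depend on $v$.

Apply this to $\tilde h$ on $\Lambda$. The second bound gives $\tilde h_{X_T}\le bn+C\omega$. By the first, the time that $X$ spends before $S(\bs)$ at vertices with $\tilde h_y\le bn-C_2\omega$ is at most
\[
e^{\beta\omega}\,e^{(\beta-b)(bn-C_2\omega)}\,e^{b^2n+C\omega}\le te^{-\omega},
\]
provided $C_2$ is large. Here we used that $\beta-b$ stays bounded away from zero. The variable $T$ is independent of $(h,Y)$ and has density at most $1/t$. So w.o.p.
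\begin{equation}\label{e:height}
bn-C_2\omega\le\tilde h_{X_T}\le bn+C\omega .
\end{equation}

The set $\Lambda$ meets at most $e^{C(n-m)}$ of the $m$-cells, and $\Var(h_y^m-\bar h)\le Cn$ for $y\in\Lambda$. By a union bound, w.o.p.\ $|h^m_y-\bar h|\le C\sqrt{n(n-m)}$ throughout $\Lambda$. Together with \eqref{e:height}, this gives the estimate on $\phi_m(X_T)$.

\step3 Let $j^-:=\lfloor n-C_3\omega\rfloor$. Apply \eqref{e:fm} to $h-h_0^{j^-}$ on $\B_{j^-}(0)$, and use \eqref{e:avg}. If $C_3$ is large, then w.o.p.\ no vertex of $\B_{j^-}(0)$ visited by time $\bs$ has $\tilde h_y\ge bn-C_2\omega$. By \eqref{e:height}, $\ell(0,X_T)>j^-$.

It remains to check that $X_T$ is $m$-regular. For $N=\infty$, this follows from $j^-\ge m+1$. For $N<\infty$, in the first case of Step~2 it follows from Lemma~\ref{l:cov}. In the second case, apply \eqref{e:fm} to $h$ on $\{y:\Var h_y\le j^-\}$. As before, w.o.p.\ $\Var h_y>j^-\ge m+2K+1$ at $y=X_T$.
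\end{proof}

\appendix
\section{Random walk estimates}
We use the following standard facts about the rate-one walk on $\T_N$, $N\le\infty$; see \cite{LL}. Write $r=1\vee\|x-y\|$, and read $N^{-d}$ as $0$ when $N=\infty$. The heat kernel satisfies
\begin{equation}\label{e:hk}
\begin{aligned}
\P_y(Y_s=x)&\le C\bigl((s\vee r^2)^{-d/2}+N^{-d}\bigr)&&\text{for all }s\ge0,\\
\P_y(Y_s=x)&\ge c\bigl(s^{-d/2}+N^{-d}\bigr)&&\text{for }s\ge r^2/2 .
\end{aligned}
\end{equation}
On the torus these bounds follow from the Gaussian estimates on $\Z^d$ by summing over periodic images. We also have
\begin{equation}\label{e:std}
\E_yL_{H_x}(y)\le C(1+\ell(x,y)),\qquad
\min_{y\in\B_j(x)}\P_y\bigl(H_x<H_{\B_{j+1}(x)^c}\bigr)\ge ce^{-dj}.
\end{equation}
The first inequality is the usual bound on the effective resistance between $x$ and $y$. Integrating \eqref{e:hk} gives
\begin{equation}\label{e:green}
\E_yL_u(x)\le CuN^{-d}+C\begin{cases}1+\log_+(u/r^2),&d=2,\\ r^{2-d},&d\ge3.\end{cases}
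\end{equation}

\begin{lem}\label{l:rw}
In {\rm(a)--(c)}, let $\bs$ satisfy \eqref{e:bs}.
\begin{enumerate}[(a)]
\item If $j\sim n$, then $\sup_{\ell(x,y)\ge j}\P_y(H_x\le\bs)\to0$.
\item Let $N=\infty$ and $m'=(m+n)/2$. If $\ell(0,z)\ge n-C\omega$, then $\P_0(H_{\B_{m'}(z)}\le\bs)\le C'n^{-1/10}$.
\item There is a sequence $0\le\epsilon_0\to0$ with the following property. Let $d\ge3$ and $0\le j\le m$, and let $\mathcal R$ be the number of vertices of $\B_j(x)$ visited by time $\bs$. Then $\P_y(\mathcal R>ae^{(b^2/2+\epsilon_0)j})\le2e^{-ca}$ for all $x,y$ and $a>0$.
\item Let $N<\infty$, fix $J$ and $\epsilon>0$, and let $x_1,\dots,x_J$ have mutual distances at least $c_JN$. For large $N$, we have $\sum_iL_{\epsilon N^d\fg_N}(x_i)\ge c\,\fg_N$ with probability at least $1-Ce^{-c\epsilon J}$. Here $c$ and $C$ depend only on $d$.
\end{enumerate}
\end{lem}

\begin{proof}
For any set $\mathsf A$, the strong Markov property gives
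\[
\P_y(H_{\mathsf A}\le\bs)\le\frac{\E_yL_{2\bs}(\mathsf A)}{\min_{y'\in\mathsf A}\E_{y'}L_{\bs}(\mathsf A)} .
\]

(a) For $d\ge3$, the numerator is $o(1)$ by \eqref{e:green} and \eqref{e:bs}, and the denominator is at least $c$. For $d=2$, the denominator is at least $cn$. In this case $b=2$, so $\log_+(\bs e^{-2j})=o(n)$. Moreover $\bs/N^2=o(n)$, because either $\bs\le N^2$ or $\log N\le Cn$. So the numerator is $o(n)$.

(b) For $d=2$, the numerator is at most $C\omega e^{2m'}$, and the denominator is at least $c(n-m)e^{2m'}$. The ratio is $O(n^{-1/10})$. For $d\ge3$, the denominator is at least $ce^{2m'}$, and the ratio is at most $Ce^{-(d-2)(n-m'-C\omega)}$, which is smaller.

(c) Let $\epsilon_0:=C\omega/n$, with $C$ from \eqref{e:bs}, and $d':=d\wedge(b^2/2+\epsilon_0)$. Then $d'\ge2$ and $\bs\le N^{d'}$. As $e^j\le N$, the bound \eqref{e:green} gives
\[
\sup_y\E_y\mathcal R\le C\sup_y\E_yL_{\bs+1}(\B_j(x))\le C\bigl(e^{2j}+e^{dj}N^{d'-d}\bigr)\le Ce^{d'j}.
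\]
By Markov's inequality and the strong Markov property, each further batch of $\lceil2Ce^{d'j}\rceil$ vertices is visited with conditional probability at most $1/2$. This gives the exponential tail.

(d) Let $u:=N^d\fg_N/J$ and $I:=\sum_iL_u(x_i)$. For $N$ large in terms of $J$, the bounds \eqref{e:hk} and \eqref{e:green} give $c\,\fg_N\le\E_yI\le C\fg_N$ for every $y$. The Markov property gives $\E_yI^2\le2(C\fg_N)^2$. By the Paley--Zygmund inequality, $\P_y(I\ge c'\fg_N)\ge c'$. Apply this on $\lfloor\epsilon J\rfloor$ consecutive time intervals of length $u$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AZ} L.-P. Arguin and O. Zindy. Poisson--Dirichlet statistics for the extremes of a log-correlated Gaussian field. \emph{Ann. Appl. Probab.} 24 (2014).
\bibitem{BC} G. Ben Arous and J. \v Cern\'y. The arcsine law as a universal aging scheme for trap models. \emph{Comm. Pure Appl. Math.} 61 (2008).
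\bibitem{BCM} G. Ben Arous, J. \v Cern\'y and T. Mountford. Aging in two-dimensional Bouchaud's model. \emph{Probab. Theory Related Fields} 134 (2006).
\bibitem{Ber} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22 (2017).
\bibitem{BG} F. Bertacco and E. Gwynne. Liouville Brownian motion and quantum cones in dimension $d>2$. arXiv:2501.15936.
\bibitem{BL} M. Biskup and O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330 (2018).
\bibitem{BrL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976).
\bibitem{CLRS} X. Cao, P. Le Doussal, A. Rosso and R. Santachiara. Liouville field theory and log-correlated random energy models. \emph{Phys. Rev. Lett.} 118 (2017).
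\bibitem{CL} D. Carpentier and P. Le Doussal. Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models. \emph{Phys. Rev. E} 63 (2001).
\bibitem{CGL} A. Cortines, J. Gold and O. Louidor. Dynamical freezing in a spin glass system with logarithmic correlations. \emph{Electron. J. Probab.} 23 (2018).
\bibitem{CLMS} A. Cortines, O. Louidor, H. Ma and A. Svejda. Aging in a spin glass with logarithmic correlations. arXiv:2608.13361.
\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45 (2017).
\bibitem{GN} S. Ganguly and K. Nam. Universality of Poisson--Dirichlet law for log-correlated Gaussian fields via level set statistics. arXiv:2302.03010.
\bibitem{GG} S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31 (1998).
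\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{Man} G. S. Manning. Limiting laws and counterion condensation in polyelectrolyte solutions I. \emph{J. Chem. Phys.} 51 (1969).
\bibitem{Sch} F. Schweiger. The maximum of the four-dimensional membrane model. \emph{Ann. Probab.} 48 (2020).
\end{thebibliography}

\end{document}
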